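\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{assumptionM}{Assumption (M)}
\newtheorem*{assumptionH}{Assumption (H)}

\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\hR}{\widehat{\mathcal R}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\MI}{\mathrm I}
\newcommand{\SSS}{\mathsf{SSS}}
\newcommand{\DHR}{\mathsf{DHR}}
\newcommand{\Amp}{\mathsf{Amp}}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
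\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}

\title{The category of anyon sectors for states\\ with decaying mutual information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study pure states of two-dimensional quantum spin systems whose mutual information decays at least as a summable power of the distance. We prove that every periodic state of this kind satisfies approximate Haag duality and has finitely many irreducible anyon sectors. Every sector is a direct sum of these, and the finite sectors form a unitary modular tensor category, whose total quantum dimension is an explicit limit of entropies. For non-periodic states the same holds if approximate Haag duality is assumed. In particular, the entire sector category of Kitaev's quantum double model is the category of separable unitary representations of $\cD(G)$, without any duality or finiteness hypothesis.
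\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The anyons of a two-dimensional topological phase are expected to form a unitary modular tensor category (UMTC) \cite{Kit06}. There should be finitely many types, each should have an antiparticle, and only the vacuum should braid trivially with all others. Sector theory turns this expectation into a question about a single pure state of the infinite system. One considers the representations of the observable algebra that are equivalent to the vacuum representation outside any cone. Under a form of Haag duality they constitute a braided ${\rm C}^*$-tensor category \cite{Naa11,Oga22}. This construction does not itself provide finiteness, antiparticles or modularity.

These properties have been established for particular models. Building on the classification in \cite{BV}, Bols, Hamdan, Naaijkens and Vadnerkar \cite{BHNV} treated the quantum double model \cite{Kit03} of a finite group $G$. Assuming Haag duality, they identified the sectors with finite dimensional endomorphism algebra with $\Rep_f\cD(G)$. Bols and Kj\ae r \cite{BK} proved the corresponding statement for Levin--Wen models. Both papers leave open whether there are sectors beyond direct sums of the finite ones. Haag duality has since been proved for large families of fixed point models \cite{OPR,NPW}. Kato and Ogata \cite{KO} obtained Haag duality, a classification of simple sectors, and conjugates for all states that obey the two exact entropy identities of the entanglement bootstrap \cite{SKK}.

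Here we replace exact solvability by one inequality.

\begin{theorem*}[Informal]
Let $\omega$ be a periodic pure state of a two-dimensional spin system. Suppose that the mutual information of disjoint finite regions satisfies
\[
\MI(X:Y)\le c\sum_{x\in X,\,y\in Y}|x-y|^{-\alpha}\qquad\text{for some }\alpha>4 .
\]
Then $\omega$ satisfies approximate Haag duality, its finite sectors form a UMTC, and every sector is a direct sum of irreducible ones.
\end{theorem*}

The precise statement, Theorem~\ref{thm:main}, needs decay only for convex $X$. It refers to no Hamiltonian and allows a non-zero correlation length. It covers every periodic frustration free model with local topological order on convex regions, and it answers the question of \cite{BHNV}. Periodicity is used only to obtain Haag duality, which can fail for non-periodic gapped ground states \cite{WW}.

The proof has three parts. First, we show that the Jones index of the inclusion measuring the failure of Haag duality is the exponential of a conditional mutual information. Liu and van Luijk \cite{LvL} proved that this conditional mutual information vanishes exactly when Haag duality holds. Like them, we use approximate recovery and a duality for conditional entropy. For two cones the quantity is the topological entanglement entropy in the form of \cite{LW06}. Its relation to the index and the total quantum dimension was studied in \cite{Naa13,FNO}, and a direct relation between the last two was anticipated in \cite{LvL}.

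Second, we bound this quantity by mutual informations of regions that touch only in a few corners. Concentrating the cost in corners is an idea familiar from \cite{BPT}. The bound gives finite index for two cones. By the chain rule it also bounds the \emph{sum} of the duality defects of arbitrarily many single cones, provided that the state is periodic. Since the index takes no value between $1$ and $2$, most of these defects vanish.

Third, we deduce modularity from finite index. Here we follow the strategy of Kawahigashi, Longo and M\"uger \cite{KLM} for conformal nets, which Naaijkens \cite{Naa13} adapted to bound the number of sectors of a spin system. The proof in \cite{KLM} takes conjugates from a PCT symmetry, which is not available here. We instead construct a sector directly from the conditional expectation of the two-cone inclusion, and find the conjugates inside it.

The paper is organized as follows. Section~\ref{sec:setup} contains the setting and the results. The index formula is proved in Section~\ref{sec:index}. In Section~\ref{sec:decay} we derive the split property, finite index and Haag duality. Section~\ref{sec:twocone} analyses the two-cone inclusion, Section~\ref{sec:simple} the simple objects, and Section~\ref{sec:proof} completes the proofs. The appendices contain standard facts on subfactors and two computations for the quantum double model.

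\section{Setup and main result}\label{sec:setup}

\subsection{The spin system and its state}

Let $\Gamma\subset\mathbb R^2\setminus\{0\}$ be uniformly discrete and relatively dense. Each site $x\in\Gamma$ carries a Hilbert space of dimension $d_x$, with $2\le d_x\le d$. We write $\cA_X$ for the quasi-local algebra of $X\subset\Gamma$, and $\cA=\cA_\Gamma$. A subset of $\mathbb R^2$ also denotes the set of sites it contains. Fix a pure state $\omega$ with GNS triple $(\pi_0,\cH,\Omega)$, and identify $\cA$ with $\pi_0(\cA)$. We call $\omega$ \emph{periodic} if $\Gamma$, the dimensions $d_x$ and $\omega$ are invariant under a lattice $\mathbb L\cong\mathbb Z^2$ of translations.

For finite $X$, let $S(X)$ be the von Neumann entropy of $\omega$ on $\cA_X$, with natural logarithms. Juxtaposition of regions denotes disjoint union. We use the usual notation $S(X|Y)$, $\MI(X:Y)$ and $\MI(X:Y|Z)$. For infinite $Y$, the first two are defined as monotone limits over finite subsets of $Y$. If $O$ has finite complement, then $\cH=\cH_{O^c}\otimes\cH_O$ and $\Omega$ has finite Schmidt rank, so $O$ may be treated as a finite system purifying $O^c$.

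Let $K^{+r}$ denote the $r$-neighbourhood of $K\subset\mathbb R^2$.

\begin{assumptionM}
There are $c,\eta>0$ such that, for every bounded convex $K\subset\mathbb R^2$ and every $Y\subset\Gamma\setminus K$,
\begin{equation}\label{eq:M}
\MI(K:Y)\le c\int_{K^{+1}}\big(1+\dist(z,Y)\big)^{-2-\eta}\,d^2z .
\end{equation}
\end{assumptionM}

The bound in the informal theorem implies (M), as one sees by summing over $y$ first.

For $A\subset\Gamma$ and finite $C\subset\Gamma$, define the \emph{defects}
\begin{equation}
\delta_A(C):=S(C\,|\,A\setminus C)+S(C\,|\,A^c\setminus C),\qquad \delta(A):=\sup_C\delta_A(C).
\end{equation}

\subsection{Cone algebras and Haag duality}

For $X\subset\Gamma$ put $\cR(X):=\cA_X''$. This is a factor, because $\omega$ is pure. An \emph{arc} is a connected set $I\subset S^1$ such that $I$ and $I^c$ both have non-empty interior. We also write $I$ for the cone $\{x\in\Gamma:x/|x|\in I\}$. The notation $I\Subset J$ means that the closure of $I$ lies in the interior of $J$. The dual cone algebra is
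\[
\hR(I):=\cR(I^c)'\supset\cR(I),
\]
and Haag duality for $I$ says that this inclusion is an equality.

\begin{assumptionH}
$\hR(I)\subset\cR(J)$ whenever $I\Subset J$.
\end{assumptionH}

By \cite[Theorem 2.5]{AHD}, this condition is equivalent to the approximate Haag duality of \cite{Oga22}. The position of the apex plays no role, since every cone lies in any wider cone with the same axis direction up to finitely many sites.

\subsection{The category of sectors}

A \emph{sector} is a non-zero representation of $\cA$ on a separable Hilbert space whose restriction to every cone is unitarily equivalent to that of $\pi_0$. Under (M) the cone algebras are properly infinite (Lemma~\ref{lem:split}). A representation is then a sector if and only if it extends normally to every $\cR(I)$. Subrepresentations and countable direct sums of sectors are therefore sectors. We denote all the normal extensions of a sector by the same symbol.

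A sector is \emph{localized} in $I$ if it acts on $\cH$ and equals $\pi_0$ on $\cA_{I^c}$. Every sector has a representative localized in any given arc.

Assume (M) and (H). We recall the standard construction \cite{Naa11,Oga22,BHNV,AHD}. Fix a forbidden direction, and call an arc allowed if its closure avoids this direction. A sector localized in an allowed arc extends to an endomorphism of the ${\rm C}^*$-algebra generated by the $\cR(I)$ with $I$ allowed. These endomorphisms and their intertwiners form a ${\rm C}^*$-tensor category $\SSS$, with product $\rho\sigma:=\rho\circ\sigma$. Cutting the circle at the forbidden direction orders the allowed arcs. The category has a unitary braiding $b$, with $b(\rho,\sigma)=1$ whenever $\rho$ is localized in an arc strictly preceding one in which $\sigma$ is localized. We write $\SSS_f$ for the full subcategory of objects with finite dimensional endomorphism algebra. Zero objects are disregarded throughout.

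\begin{lemma}\label{lem:local}
A sector localized in $I$ restricts to a normal unital endomorphism of $\hR(I)$. The intertwiners between two such sectors are exactly the elements of $\hR(I)$ that intertwine the restrictions.
\end{lemma}

\begin{proof}
Choose $J\Supset I$, so that $\hR(I)\subset\cR(J)$. The algebra $\rho(\hR(I))$ commutes with $\rho(\cA_{J\setminus I})=\cA_{J\setminus I}$ and with $\rho(\cA_{J^c})=\cA_{J^c}$. It therefore lies in $\hR(I)$. An intertwiner of sectors commutes with $\cA_{I^c}$, and it intertwines on $\cR(J)$ by normality. The converse holds because $\cA_I\subset\hR(I)$ and $\cA_{I^c}$ generate $\cA$.
\end{proof}

\subsection{Main result}

For a unitary braided fusion category $\mathcal C$, let $\Hilb(\mathcal C)$ be its completion under countable direct sums.

\begin{theorem}\label{thm:main}
Let $\omega$ be a pure state satisfying {\rm(M)}. If $\omega$ is periodic, then {\rm(H)} holds. Whenever {\rm(H)} holds, we have the following.
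\begin{enumerate}[label=\rm(\roman*)]
\item There are finitely many classes of irreducible sectors $\rho_a$, and every sector is a direct sum of copies of them.
\item $\SSS_f$ is a unitary modular tensor category, and $\SSS\simeq\Hilb(\SSS_f)$ as braided ${\rm C}^*$-tensor categories.
\item Let $d_a$ be the quantum dimension of $\rho_a$. For any arcs $I,J$ with disjoint closures,
\begin{equation}\label{eq:dimension}
\delta(I\cup J)=\log\sum_a d_a^2+\delta(I)+\delta(J).
\end{equation}
All terms are finite for the two opposite quadrants centred on a coordinate axis. Moreover, $\delta(I)=0$ if and only if Haag duality holds for $I$.
\end{enumerate}
\end{theorem}

Equation~\eqref{eq:dimension} gives a rigorous form of the lower bound on topological entanglement entropy in \cite{KLLRS}. It also identifies the spurious excess as the duality defect of the two individual cones.

\begin{corollary}\label{cor:qd}
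For the quantum double model of a non-trivial finite group $G$ on the triangular lattice, Haag duality holds for every cone. The full categories $\DHR$ and $\Amp$ of {\rm\cite{BHNV}} are equivalent, as braided ${\rm C}^*$-tensor categories, to the category of unitary representations of $\cD(G)$ on separable Hilbert spaces.
\end{corollary}

For a frustration free interaction, let $P_X$ be the ground state projection of the terms supported in $X$. A frustration free state $\omega$ has \emph{local topological order} if there is $w\ge0$ such that
\begin{equation}\label{eq:ltqo}
P_{K^{+w}}\,x\,P_{K^{+w}}=\omega(x)P_{K^{+w}}\qquad\text{for all bounded convex $K$ and all $x\in\cA_K$.}
\end{equation}

\begin{corollary}\label{cor:ltqo}
If a periodic frustration free interaction has a ground state with local topological order, then this state satisfies {\rm(H)} and conclusions {\rm(i)--(iii)}.
\end{corollary}

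Levin--Wen models have local topological order on discs \cite{QW}. Part (i) therefore also confirms the expectation in \cite{BK} about their infinite sectors.

\section{An entropic formula for the index}\label{sec:index}

In this section we use only that $\omega$ is pure. Our conventions for the index are in Appendix~\ref{app:index}.

Let $C,A',B'$ be disjoint finite regions, and let $O$ be the complement of their union. Purity gives
\begin{equation}\label{eq:cmi}
S(C|A')+S(C|B')=\MI(C:O\,|\,A').
\end{equation}
By strong subadditivity, the right side can only grow when sites are moved from $A'$ or $B'$ into $C$. Hence $\delta_A(C)$ is non-negative and increasing in $C$.

\begin{theorem}\label{thm:index}
For every $A\subset\Gamma$ we have $\log[\cR(A^c)':\cR(A)]=\delta(A)$.
\end{theorem}

\begin{proof}
Write $N=\cR(A)$ and $M=\cR(A^c)'$.

\emph{The index is at most $e^{\delta(A)}$.} Let $\gamma>\delta(A)$ be finite, and let $C$ be a finite region. Choose finite $A'\subset A\setminus C$ and $B'\subset A^c\setminus C$ such that \eqref{eq:cmi} is at most $\gamma$. Let $\tilde O$ be a copy of the system $O$.

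The theorem of Fawzi and Renner \cite{FR} provides a channel from $A'$ to $A'\tilde O$ that maps $\omega_{CA'}$ to a state of fidelity at least $e^{-\gamma/2}$ with $\omega_{CA'O}$. Here the fidelity is $\|\sqrt\rho\sqrt\sigma\|_1$. A Stinespring isometry of this channel, tensored with the identity on $CB'O$, is an isometry
\[
V:\cH\to\mathcal K:=(\cH_C\otimes\cH_{A'}\otimes\cH_{\tilde O})\otimes(\cH_{B'}\otimes\cH_O\otimes\cH_{\rm env}).
\]
Let $W:\cH\to\mathcal K$ rename $O$ as $\tilde O$ and apply an isometry from $\cH_{B'}$ into the second bracket. By Uhlmann's theorem we can choose this isometry so that $|\langle W\Omega,V\Omega\rangle|\ge e^{-\gamma/2}$. The contraction $m_C:=W^*V$ commutes with $\cA_C$.

Any $x\in M$ acts only on $C\cap A$, $A'$ and $O$. Let $\tilde x$ be the same operator on $\mathcal K$, acting on $\tilde O$ in place of $O$, and put
\[
\Phi_C(x):=V^*\tilde xV\in\cA_{(C\cap A)\cup A'}\subset N .
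\]
The map $\Phi_C$ is unital, completely positive and $\cA_{C\cap A}$-bimodular. Since $Wx=\tilde xW$ for all $x\in M$, the projection $WW^*$ commutes with every $\tilde x$. Consequently
\[
x\mapsto\Phi_C(x)-m_C^*xm_C=V^*(1-WW^*)\,\tilde x\,(1-WW^*)V
\]
is completely positive.

Let $C$ increase to $\Gamma$ and take weak limits along an ultrafilter. The limit $m$ of $m_C$ commutes with $\cA$, so it is a scalar, and $|m|^2\ge e^{-\gamma}$. The pointwise limit $\Phi:M\to N$ is unital, completely positive and $\cA_A$-bimodular. For $x\ge0$ and $\xi\in\cH$, weak lower semicontinuity of the norm gives
\[
\langle\xi,\Phi(x)\xi\rangle\ge\lim\|x^{1/2}m_C\xi\|^2\ge e^{-\gamma}\langle\xi,x\xi\rangle .
\]
The same holds for matrices over $M$, so $\Phi-e^{-\gamma}\id$ is completely positive.

Let $\Phi_0$ be the normal part of $\Phi$. Taking normal parts preserves bimodularity and complete positivity, and it fixes $\id$. Thus $\Phi_0-e^{-\gamma}\id$ is completely positive, and $\Phi_0$ is $N$-bimodular by normality. The element $\Phi_0(1)$ is central in $N$, hence a scalar $t\in[e^{-\gamma},1]$. Then $\Phi_0/t$ is a normal conditional expectation showing that $[M:N]\le e^\gamma$.

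\emph{The index is at least $e^{\delta(A)}$.} Suppose that $\mu=[M:N]$ is finite, and fix $C$. Write $\cH=\cH_C\otimes\cH_{C^c}$. On $\cH_{C^c}$ consider $N_0=\cR(A\setminus C)$ and $M_0=\cR(A^c\setminus C)'$. The inclusion $N\subset M$ is $N_0\subset M_0$ tensored with $\cA_{C\cap A}$. So there is a normal conditional expectation $\cE:M_0\to N_0$ with $\mu\cE-\id$ completely positive.

For a von Neumann algebra $P$ on $\cH_{C^c}$, define
\[
S(C|P):=-D\big(\omega|_{\cA_C\otimes P}\,\big\|\,\Tr\otimes\,\omega|_P\big),
\]
where $D$ is Araki's relative entropy. For $P=\cR(Y)$ this equals $S(C|Y)$, by martingale convergence. We use two known identities. The first is the duality $S(C|P')=-S(C|P)$, see \cite[Section 3]{LvL}. The second is the chain rule
\[
D(\varphi\,\|\,\psi\circ\cE')=D(\varphi|_{Q}\,\|\,\psi)+D(\varphi\,\|\,\varphi\circ\cE')
\]
for a faithful normal conditional expectation $\cE'$ onto $Q$, see \cite[Chapter 5]{OP}.

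The duality gives $\delta_A(C)=S(C|N_0)-S(C|M_0)$. Apply the chain rule on $\cA_C\otimes M_0$, first for the normalized partial trace over $C$ and then for $\id\otimes\cE$. This gives
\[
-S(C|M_0)\le D\big(\omega\,\|\,\Tr\otimes(\omega\circ\cE)\big)=-S(C|N_0)+D\big(\omega\,\|\,\omega\circ(\id\otimes\cE)\big).
\]
The last term is at most $\log\mu$, because $\omega\le\mu\,\omega\circ(\id\otimes\cE)$. Hence $\delta_A(C)\le\log\mu$.
\end{proof}

\section{Consequences of the decay of mutual information}\label{sec:decay}

Throughout this section we assume (M).

\subsection{The split property}

\begin{lemma}\label{lem:split}
Each $\cR(I)$ is properly infinite. If $I$ and $J$ have disjoint closures, then $xy\mapsto x\otimes y$ extends to an isomorphism $\cR(I)\vee\cR(J)\cong\cR(I)\vt\cR(J)$, and there is a type {\rm I} factor between $\cR(I)$ and $\cR(J)'$.
\end{lemma}

\begin{proof}
Suppose that the factor $\cR(I)$ is finite. Then $\omega|_{\cA_I}$ is quasi-equivalent to the trace, so the two states agree asymptotically in norm far from the origin \cite[Corollary 2.6.11]{BR}. By (M) there is a radius $r$ such that $\MI(x:B_x^c)<1$ for every site $x$, where $B_x$ is the ball of radius $r$ around $x$. Let $x$ tend to infinity with $B_x$ inside the cone. Then
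\[
\MI(x:B_x^c)=S(x)+S(B_x)-S(B_x\setminus x)=2\log d_x+o(1).
\]
This contradicts $2\log2>1$.

One of the two arcs, say $I$, is shorter than $\pi$. Its truncated cones are convex, and the distance of a point $z$ of this cone from the cone $J$ is at least a constant times $|z|$. By (M), there is a bound $k$ on the mutual information between finite subsets of $I$ and $J$. On each such pair of subsets, $\omega$ has fidelity at least $e^{-k/2}$ with the product of its marginals. Therefore
\[
\big\|\,\omega|_{\cA_{I\cup J}}-\omega|_{\cA_I}\otimes\omega|_{\cA_J}\big\|\le2\sqrt{1-e^{-k}}<2 .
\]
These two factor states are not disjoint, so they are quasi-equivalent. This gives the isomorphism. Both algebras have properly infinite commutant, so the isomorphism is implemented by a unitary $\cH\to\cH\otimes\cH$. The preimage of $B(\cH)\otimes1$ is the required type I factor.
\end{proof}

\subsection{Regions that meet in corners}

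\begin{lemma}\label{lem:corner}
Let $P$ be a compact convex polygon, and let $Q$ be a finite union of closed, possibly unbounded, polygons. Suppose that $P\cap Q$ is finite and non-empty. Then $\MI(LP:LQ)$ is bounded uniformly over all $L>0$ for which $L(P\cap Q)$ contains no site.
\end{lemma}

\begin{proof}
Near a common point, $P$ and $Q$ agree with closed conical sets that meet only at the apex. Together with compactness this gives $\kappa>0$ such that $\dist(z,Q)\ge\kappa\dist(z,P\cap Q)$ for all $z\in P$. This inequality is invariant under scaling. Up to a constant independent of $L$, the right side of \eqref{eq:M} is thus bounded by
\[
\sum_{p\in P\cap Q}\int_{\mathbb R^2}(1+|z-Lp|)^{-2-\eta}\,d^2z ,
\]
which is finite and does not depend on $L$.
\end{proof}

We apply this to two configurations. Each consists of a polygon $P$ and a vector $u_i$ for each of its sides.
\begin{enumerate}[label=(\alph*)]
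\item $P=[-1,1]^2$, and $u_i$ is one quarter of the outward unit normal of side $i$.
\item $P$ is a segment, regarded as a polygon with two sides, and $u_+=-u_-$ is transversal to it.
\end{enumerate}
Let $\Delta_i(t)$ be the closed triangle whose base is side $i$ and whose apex is the midpoint of that side plus $tu_i$. Put $P(t)=P\cup\bigcup_i\Delta_i(t)$. For $0<t\le3$ these sets are convex and nested, and their boundaries meet only in the vertices of $P$.

Divide the sides into two classes. Let $C$ be the set of sites in $LP(2)$. Let $A'$ be the set of sites in the regions $L(\Delta_i(3)\setminus\Delta_i(2))$ with $i$ in the first class, and define $B'$ likewise for the second class.

\begin{proposition}\label{prop:pinch}
For each configuration there is a constant $k_0$ such that
\[
S(C|A')+S(C|B')\le k_0
\]
for all $L>0$ for which no vertex of $LP$ is a site.
\end{proposition}

\begin{proof}
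Let $O$ be the complement of $CA'B'$. Let $C_0$ be the set of sites in $LP(1)$, and put $Z=C\setminus C_0$. Let $Y_i$ be the set of sites in $L(\Delta_i(3)\setminus\Delta_i(1))$. Write $Y_A=A'Z_A$ and $Y_B=B'Z_B$ for the unions of the $Y_i$ over the two classes, so that $Z=Z_AZ_B$.

Purity gives $\MI(C:O)=S(C)+S(CA'B')-S(A'B')$, and hence
\[
S(C|A')+S(C|B')=\MI(A':B'|C)+\MI(C:O)-\MI(A':B').
\]
Next we remove $C_0$ from the conditioning system. By strong subadditivity and the Araki--Lieb inequality,
\begin{align*}
\MI(A':B'|C)-\MI(A':B'|Z)&=S(C_0|A'Z)+S(C_0|B'Z)-S(C_0|Z)-S(C_0|A'B'Z)\\
&\le S(C_0|Z)+S(C_0)=\MI(C_0:C^c).
\end{align*}
Finally, the chain rule and subadditivity give
\[
\MI(A':B'|Z)\le\MI(Y_A:Y_B)\le\sum_iS(Y_i)-S\Big(\bigcup_iY_i\Big)\le\sum_i\MI\Big(Y_i:\bigcup_{j\ne i}Y_j\Big).
\]
Altogether,
\[
S(C|A')+S(C|B')\le\MI(C:O)+\MI(C_0:C^c)+\sum_i\MI\Big(Y_i:\bigcup_{j\ne i}Y_j\Big).
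\]
The first arguments on the right lie in the convex polygons $LP(2)$, $LP(1)$ and $L\Delta_i(3)$. The second arguments lie in dilates of fixed closed polygonal sets, which meet these polygons only in vertices of $LP$. Lemma~\ref{lem:corner} bounds every term.
\end{proof}

\begin{corollary}\label{cor:finite}
Let $Q_1,\dots,Q_4$ be consecutive arcs partitioning the circle, with endpoints in the diagonal directions. Then $[\cR(Q_2\cup Q_4)':\cR(Q_1\cup Q_3)]<\infty$.
\end{corollary}

\begin{proof}
Use configuration (a), with opposite sides in the same class. Then $A'\subset Q_1\cup Q_3$ and $B'\subset Q_2\cup Q_4$, so $\delta_{Q_1\cup Q_3}(C)\le k_0$. The regions $C$ exhaust $\Gamma$ as $L\to\infty$. The claim follows from Theorem~\ref{thm:index}.
\end{proof}

\subsection{Haag duality for periodic states}

\begin{proposition}\label{prop:haag}
If $\omega$ is periodic, then {\rm(H)} holds.
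\end{proposition}

\begin{proof}
Let $I\Subset J$. Choose an arc $I_*$ with $I\Subset I_*\Subset J$, of length different from $\pi$, whose endpoints are the directions of two vectors $p,q\in\mathbb L$. Taking commutants shows that (H) for $(I,J)$ is equivalent to (H) for $(J^c,I^c)$. We may therefore assume that $I_*$ is shorter than $\pi$.

Use configuration (b) with $P=[p,q]$ and $u_+=-(p+q)/2$. The triangle $\Delta_+(t)$ has apex $a(t)=(1-t)(p+q)/2$. Let $A'$ belong to the side $-$ and $B'$ to the side $+$, and let $k_0$ be the constant of Proposition~\ref{prop:pinch}.

Consider the open convex cone with apex $a(t)$ whose boundary rays pass through $p$ and $q$, and let $I(t)$ be its arc of directions. For $t$ close to $1$ we have $I\Subset I(t)\Subset J$. Choose $n$ with $n\log2>k_0$, rational numbers $t_1,\dots,t_n$ that are this close to $1$, and numbers $s_k$ with
\[
0<t_1<s_1<t_2<s_2<\dots<t_n<s_n=2 .
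\]
Let $L$ run through positive integers for which all $La(t_k)$ belong to $\mathbb L$. Since $0\notin\Gamma$, the points $Lp$ and $Lq$ are not sites. Partition $C$ into the sets of sites
\[
C_1=L\big(\Delta_-(2)\cup\Delta_+(s_1)\big),\qquad C_k=L\big(\Delta_+(s_k)\setminus\Delta_+(s_{k-1})\big)\quad(1<k\le n).
\]

Let $\Lambda_k$ be the translate of the cone $I(t_k)$ by $La(t_k)$. Its boundary rays pass through $Lp$ and $Lq$. Apart from these two points, it contains $L\Delta_-(3)$ and $L\Delta_+(s)$ for every $s<t_k$. Its intersection with $L\Delta_+(3)$ lies in $L\Delta_+(t_k)$. Thus
\[
A'C_1\cdots C_{k-1}\subset\Lambda_k\setminus C_k,\qquad B'C_{k+1}\cdots C_n\subset\Lambda_k^c\setminus C_k .
\]
By strong subadditivity and the chain rule,
\begin{align*}
\sum_{k=1}^n\delta_{\Lambda_k}(C_k)&\le\sum_{k=1}^n\Big[S(C_k|A'C_1\cdots C_{k-1})+S(C_k|B'C_{k+1}\cdots C_n)\Big]\\
&=S(C|A')+S(C|B')\le k_0 .
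\end{align*}

Let $B_r$ be the ball of radius $r$ around the origin. For large $L$, each $C_k$ contains the translate of $B_r$ by $La(t_k)$. Monotonicity of the defect and periodicity give $\sum_k\delta_{I(t_k)}(B_r)\le k_0$. Letting $r\to\infty$, we obtain $\sum_k\delta(I(t_k))\le k_0$.

Hence $\delta(I(t_k))<\log2$ for some $k$. By Theorem~\ref{thm:index}, the inclusion $\cR(I(t_k))\subset\hR(I(t_k))$ has index less than $2$, so it is an equality. We conclude that
\[
\hR(I)\subset\hR(I(t_k))=\cR(I(t_k))\subset\cR(J).\qedhere
\]
\end{proof}

\section{The two-cone inclusion}\label{sec:twocone}

In this section and the next we assume (M) and (H).

A \emph{pair} is an ordered pair $E=(I_1,I_3)$ of arcs with disjoint closures. We denote the two complementary arcs by $I_2$ and $I_4$, and put
\[
N(E):=\hR(I_1)\vee\hR(I_3)\ \subset\ M(E):=\cR(I_2\cup I_4)',\qquad\mu(E):=[M(E):N(E)].
\]
By (H) and Lemma~\ref{lem:split}, $N(E)\cong\hR(I_1)\vt\hR(I_3)$. The inclusion is irreducible, since an element of $N(E)'\cap M(E)$ commutes with $\cA$.

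Pairs are ordered by componentwise inclusion. By enlarging and shrinking one arc at a time, any two pairs can be joined by a finite chain in which consecutive pairs are comparable.

\subsection{Independence of the cones}

The following two lemmas adapt \cite[Proposition 5]{KLM} to approximate duality.

\begin{lemma}\label{lem:restrict}
Let $F=(J_1,J_3)$ be contained in $E=(I_1,I_3)$. Suppose that either $P_i=\hR(I_i)$ for $i=1,3$, or else $P_i=\cR(I_i)$ and $J_i\Subset I_i$ for $i=1,3$. Let $\cE$ be a normal conditional expectation onto $P_1\vee P_3$ from an algebra containing $M(F)$. Then $\cE$ restricts to a conditional expectation $M(F)\to N(F)$.
\end{lemma}

\begin{proof}
In both cases $\hR(J_i)\subset P_i$, so $\cE$ fixes $N(F)$. An element $x\in M(F)$ commutes with the subalgebras $\cA_{I_i\setminus J_i}\subset P_i$, and hence so does $\cE(x)$. By the commutation theorem for tensor products,
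\[
\cE(x)\in\big(P_1\cap\cA_{I_1\setminus J_1}'\big)\vt\big(P_3\cap\cA_{I_3\setminus J_3}'\big)=\hR(J_1)\vt\hR(J_3).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:constant}
The index $\mu=\mu(E)$ is finite and independent of $E$.
\end{lemma}

\begin{proof}
Say that $F=(J_2,J_4)$ \emph{interlaces} $E$ if $J_2\Subset I_2$ and $J_4\Subset I_4$. In this case (H) implies that $N(E)$ commutes with $M(F)$. The inclusion
\[
\cR(I_2)\vee\cR(I_4)=M(E)'\subset N(E)'
\]
has index $\mu(E)$. If this is finite, Lemma~\ref{lem:restrict} applies to its conditional expectation and gives $\mu(F)\le\mu(E)$. Interlacing is a symmetric relation, so $\mu(F)=\mu(E)$.

Two comparable pairs are interlaced by a common third pair. Hence $\mu$ is constant. To see that it is finite, apply Lemma~\ref{lem:restrict} to the conditional expectation from Corollary~\ref{cor:finite}, with $J_1\Subset Q_1$ and $J_3\Subset Q_3$.
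\end{proof}

\subsection{Sectors from the conditional expectation}

Fix $E$, write $N=N(E)$ and $M=M(E)$, and let $\cE:M\to N$ be the unique normal conditional expectation. As recalled in Appendix~\ref{app:index}, there is $v\in M$ with
\begin{equation}\label{eq:basis}
\cE(vv^*)=1,\qquad v^*v=\mu .
\end{equation}
Every element of $M$ is uniquely of the form $sv$ with $s\in N$. The formula $\theta(n)=\cE(vnv^*)$ defines an endomorphism of $N$ of dimension $\mu$, with $vn=\theta(n)v$.

Realize $N$ on $\cH\otimes\cH$ as $\hR(I_1)\vt\hR(I_3)$. There it is the commutant of $\cA_{I_1^c}\otimes\cA_{I_3^c}$. We can thus define a representation $\Theta$ of $\cA\otimes\cA$ on $\cH\otimes\cH$ by
\[
\Theta=\theta\ \text{ on }\cA_{I_1}\otimes\cA_{I_3},\qquad\Theta=\pi_0\otimes\pi_0\ \text{ on }\cA_{I_1^c}\otimes\cA_{I_3^c}.
\]
Its two legs are $\Pi(x)=\Theta(x\otimes1)$ and $\Pi'(x)=\Theta(1\otimes x)$.

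From now on, a subscript $i$ on a sector indicates a representative localized in $I_i$. For endomorphisms $\alpha,\beta$ of $N$, we write $\Hom_N(\alpha,\beta)$ for the set of $s\in N$ with $s\alpha(n)=\beta(n)s$ for all $n\in N$.

\begin{proposition}\label{prop:Theta}
The representations $\Pi$ and $\Pi'$ are sectors. The commutant of $\Theta$ is the finite dimensional algebra $\Hom_N(\theta,\theta)$. For any sectors $\rho$ and $\sigma$, the intertwiners from $\rho_1\otimes\sigma_3$ to $\Theta$ are the elements of $\Hom_N(\rho_1\otimes\sigma_3,\theta)$.
\end{proposition}

\begin{proof}
We first show that the unitary equivalence class of $\Theta$ is independent of $v$ and $E$. Another solution of \eqref{eq:basis} has the form $uv$ with $u\in N$ unitary. Using it conjugates $\Theta$ by $u$.

Now let $E\subset\tilde E$. By Lemma~\ref{lem:restrict}, the conditional expectation for $\tilde E$ extends $\cE$. By Lemma~\ref{lem:constant}, the same element $v$ therefore satisfies \eqref{eq:basis} for $\tilde E$. The resulting endomorphism $\tilde\theta$ extends $\theta$. It fixes the algebras $\cA_{\tilde I_i\setminus I_i}$, because they commute with $v$. So $(\tilde E,v)$ and $(E,v)$ define the same representation. Since any two pairs are joined by a chain, independence follows.

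By construction, $\Pi$ is a multiple of $\pi_0$ on $\cA_{I_1^c}$. Every arc occurs as $I_1^c$ for some pair, so $\Pi$ is a sector. The same argument applies to $\Pi'$.

An intertwiner as in the statement commutes with $\cA_{I_1^c}\otimes\cA_{I_3^c}$, and so lies in $N$. Choose $\tilde E$ with $I_i\Subset\tilde I_i$. Then $N\subset\cR(\tilde I_1)\vt\cR(\tilde I_3)$, and on the larger algebra $\tilde\theta$ is the normal extension of $\Theta$. The intertwining relation therefore extends to $N$. The converse is immediate, and the commutant is treated in the same way.
\end{proof}

\begin{lemma}\label{lem:frobenius}
For any sectors $\rho$ and $\sigma$, the map $s\mapsto sv$ is a linear isomorphism
\begin{equation}\label{eq:frobenius}
\Hom_N\big(\theta\circ(\id\otimes\sigma_3),\ \rho_1\otimes\id\big)\ \cong\ \Hom(\sigma_3,\rho_1).
\end{equation}
\end{lemma}

\begin{proof}
Both $\sigma_3$ and $\rho_1$ are trivial on $\cA_{I_2\cup I_4}$, so any intertwiner $t$ between them lies in $M$. By (H), $\sigma_3$ is trivial on $\hR(I_1)$ and $\rho_1$ is trivial on $\hR(I_3)$. Hence $t\in M$ is an intertwiner if and only if
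\begin{equation}\label{eq:transporter}
t\,x\,\sigma_3(y)=\rho_1(x)\,y\,t\qquad\text{for all }x\in\hR(I_1),\ y\in\hR(I_3).
\end{equation}
Write $t=sv$ and move $v$ to the right using $vn=\theta(n)v$. By uniqueness of the coefficient of $v$, equation \eqref{eq:transporter} says exactly that $s$ belongs to the left side of \eqref{eq:frobenius}.
\end{proof}

\section{Simple objects of $\SSS$}\label{sec:simple}

\subsection{Finiteness and complete reducibility}

\begin{proposition}\label{prop:finitely}
Every irreducible sector is contained in $\Pi$ and in $\Pi'$. There are only finitely many classes of irreducible sectors.
\end{proposition}

\begin{proof}
Let $\rho$ be irreducible. Lemma~\ref{lem:frobenius} with $\sigma=\rho$ gives a non-zero $s\in N$ such that $s\,\theta(x\otimes1)=(\rho_1(x)\otimes1)\,s$ for all $x\in\cA_{I_1}$. Since $s$ also commutes with $\cA_{I_1^c}\otimes1$, it intertwines $\Pi$ with a multiple of $\rho_1$. So $\Pi$ contains $\rho$, and by symmetry so does $\Pi'$.

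The centre of $\Pi(\cA)''$ commutes with both legs of $\Theta$. By Proposition~\ref{prop:Theta} it is finite dimensional. Inequivalent irreducible subrepresentations have orthogonal central supports, so there are finitely many of them.
\end{proof}

Let $\{\rho_a\}$ be a set of representatives. The next argument is the disintegration method of \cite[Appendix C]{KLM}.

\begin{proposition}\label{prop:discrete}
Every sector $\pi$ is a direct sum of copies of the $\rho_a$.
\end{proposition}

\begin{proof}
Choose countably many arcs $I^{k}\Subset J^{k}$ such that every arc is contained in some $I^{k}$. By Lemma~\ref{lem:split} and (H), there are type I factors $\cF_k$ with $\cR(I^{k})\subset\cF_k\subset\cR(J^{k})$. Let $\mathfrak K_k\subset\cF_k$ be the ideal of compact operators. Then $\pi(\cA)$ and the $\pi(\mathfrak K_k)$ generate a separable ${\rm C}^*$-subalgebra of $\pi(\cA)''$.

Disintegrate this subalgebra with respect to a maximal abelian subalgebra of $\pi(\cA)'$. This yields $\pi=\int^\oplus\pi_t\,d\nu(t)$, with $\pi_t$ irreducible for almost every $t$, together with representations of the $\mathfrak K_k$ on the fibres. By normality of $\pi$ on $\cF_k$, each $\pi(\mathfrak K_k)$ contains an increasing sequence of projections converging strongly to $1$. For almost every $t$, all the $\mathfrak K_k$ therefore act non-degenerately on the fibre.

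For such $t$, the representation of $\mathfrak K_k$ extends normally to $\cF_k$. This extension agrees with $\pi_t$ on $\cA_{I^{k}}$, because $\cA_{I^{k}}\mathfrak K_k\subset\mathfrak K_k$. Thus almost every $\pi_t$ is an irreducible sector, and so is equivalent to some $\rho_a$.

Every vector state of $\pi$ is now an integral of positive functionals that are normal in the representation $\bigoplus_a\rho_a$. The normal functionals of this representation form a separable closed subspace of $\cA^*$. The integral is therefore a Bochner integral and belongs to that subspace. Hence $\pi$ is contained in a multiple of $\bigoplus_a\rho_a$, which proves the claim.
\end{proof}

\subsection{Conjugates}

From now on we choose $E$ such that the forbidden direction lies in the interior of $I_4$, with $I_1,I_2,I_3$ in increasing order.

\begin{proposition}\label{prop:rigid}
Every $\rho_a$ has a conjugate $\rho_{\bar a}$ in $\SSS$, and
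\begin{equation}\label{eq:theta}
\theta\cong\bigoplus_a\rho_{a,1}\otimes\rho_{\bar a,3},\qquad\mu=\sum_ad_a^2 .
\end{equation}
If $T_a$ is a unitary intertwiner from $\rho_{a,1}$ to $\rho_{a,3}$, then $M$ is generated by $N$ and the $T_a$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:Theta}, $\Theta$ is a finite direct sum of irreducible representations. The legs of each summand are factor representations and sectors. By Proposition~\ref{prop:discrete} they are of type I, so the summand is of the form $\rho_a\otimes\rho_b$. Using Proposition~\ref{prop:Theta} again, we obtain
\[
\theta\cong\bigoplus_{a,b}n_{ab}\,\rho_{a,1}\otimes\rho_{b,3}
\]
with finite multiplicities. By Proposition~\ref{prop:finitely}, every label occurs in both positions. Since $\theta$ has finite dimension, so do all the endomorphisms $\rho_{a,1}$ of $\hR(I_1)$ and $\rho_{b,3}$ of $\hR(I_3)$. By Lemma~\ref{lem:local}, each of these two families consists of inequivalent irreducible endomorphisms.

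Insert the decomposition of $\theta$ into \eqref{eq:frobenius}, with $\rho=\rho_a$ and $\sigma=\rho_c$. Counting dimensions gives
\begin{equation}\label{eq:count}
\sum_bn_{ab}\,\dim\Hom(\rho_{b,3}\rho_{c,3},\id)=\begin{cases}1&\text{if }a=c,\\0&\text{otherwise.}\end{cases}
\end{equation}
The dimension on the left is $1$ if $\rho_{b,3}$ and $\rho_{c,3}$ are conjugate endomorphisms of $\hR(I_3)$, and $0$ otherwise. Taking $a=c$ shows that each $c$ has a conjugate label $\bar c$. By Lemma~\ref{lem:local}, solutions of the conjugate equations in $\hR(I_3)$ are morphisms of $\SSS$. So $\rho_{\bar c}$ is conjugate to $\rho_c$ in $\SSS$, and the dimensions of the restricted endomorphisms are the quantum dimensions. Equation \eqref{eq:count} now says that $n_{ab}$ equals $1$ for $b=\bar a$ and $0$ otherwise. This gives the decomposition in \eqref{eq:theta}. Taking dimensions gives $\mu=\sum_ad_ad_{\bar a}=\sum_ad_a^2$.

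For the last claim put $\alpha_a=\rho_{a,1}\otimes\rho_{\bar a,3}$, and consider
\[
\mathcal X_a=\{\psi\in M:\psi n=\alpha_a(n)\psi\text{ for all }n\in N\}=\Hom_N(\theta,\alpha_a)\,v .
\]
This space is one-dimensional. Choose a non-zero $r_a\in\Hom(\id,\rho_{a,3}\rho_{\bar a,3})\subset\hR(I_3)$. Applying \eqref{eq:transporter} to $t=T_a^*$ shows that $T_a^*r_a$ is a non-zero element of $\mathcal X_a$. Let $w_a\in\Hom_N(\alpha_a,\theta)$ be isometries with $\sum_aw_aw_a^*=1$. Then $w_a^*v\in\mathcal X_a$, so
\[
v=\sum_aw_a(w_a^*v)\in\sum_aN\,T_a^*r_a .
\]
Since $M=Nv$, the claim follows.
\end{proof}

\section{Modularity and proof of the main result}\label{sec:proof}

\subsection{Non-degeneracy of the braiding}

\begin{proposition}\label{prop:modular}
Assume {\rm(M)} and {\rm(H)}. An irreducible sector $\sigma$ that has trivial monodromy with every $\rho_a$ is equivalent to $\pi_0$.
\end{proposition}

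\begin{proof}
Choose $J_2\Subset I_2$, and an allowed arc $J_4\Subset I_4$ that follows $I_3$. Let $\sigma_2$ and $\sigma_4$ be representatives of $\sigma$ localized in $J_2$ and $J_4$, and let $U$ be a unitary intertwiner from $\sigma_2$ to $\sigma_4$. It commutes with all observables outside $J_2\cup J_4$. By (H) it therefore commutes with $N$.

We have $b(\rho_{a,1},\sigma_2)=1$ and $b(\sigma_2,\rho_{a,3})=1$. Naturality of the braiding gives
\[
b(\sigma_2,\rho_{a,3})\,b(\rho_{a,3},\sigma_2)=\sigma_2(T_a)T_a^*=U^*\sigma_4(T_a)UT_a^*=U^*T_aUT_a^* .
\]
In the last step we used that $T_a\in\hR(I_1\cup I_2\cup I_3)$, on which $\sigma_4$ is trivial by (H). Trivial monodromy thus means that $U$ commutes with every $T_a$. By Proposition~\ref{prop:rigid},
\[
U\in M'=\cR(I_2)\vee\cR(I_4)\cong\cR(I_2)\vt\cR(I_4).
\]

For $x\in\cA_{I_2}$ we have $U\sigma_2(x)=xU$. Moreover $\sigma_2(x)\in\cR(I_2)$, because $\sigma_2(\cA_{J_2})\subset\hR(J_2)\subset\cR(I_2)$. Choose a normal functional $\varphi$ on $\cR(I_4)$ such that $s=(\id\otimes\varphi)(U)$ is non-zero. Then $s\sigma_2(x)=xs$ for all $x\in\cA_{I_2}$. Since $s\in\cR(I_2)$, it also commutes with $\cA_{I_2^c}$. So $s$ is a non-zero intertwiner between the irreducible representations $\sigma_2$ and $\pi_0$.
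\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The first assertion is Proposition~\ref{prop:haag}. Part (i) follows from Propositions~\ref{prop:finitely} and~\ref{prop:discrete}.

By (i), the objects of $\SSS_f$ are the finite direct sums of the $\rho_a$. They have conjugates by Proposition~\ref{prop:rigid}. Products of such objects again have conjugates, and hence finite dimensional endomorphism algebras. So $\SSS_f$ is a unitary braided fusion category. Its only transparent simple object is the unit, by Proposition~\ref{prop:modular}, and it is therefore modular \cite{Mug}.

Sectors are normal on cone algebras, so the product of $\SSS$ distributes over countable direct sums. By naturality, the braiding of two direct sums is determined by that of their summands. Together with (i), this gives $\SSS\simeq\Hilb(\SSS_f)$ and proves (ii).

For (iii), take $E=(I,J)$ and consider the tower
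\[
\cR(I)\vt\cR(J)\ \subset\ \hR(I)\vt\hR(J)\ \subset\ M(E).
\]
The upper inclusion has index $\mu=\sum_ad_a^2$. Restricting and composing conditional expectations shows that the total index is finite if and only if the lower one is. By multiplicativity,
\[
[M(E):\cR(I\cup J)]=\mu\,[\hR(I):\cR(I)]\,[\hR(J):\cR(J)] .
\]
Theorem~\ref{thm:index} turns this into \eqref{eq:dimension}. It also shows that $\delta(I)=0$ is equivalent to Haag duality for $I$. Finiteness for quadrants is Corollary~\ref{cor:finite}. \qed

\subsection{Proofs of the corollaries}

We first note that (M) holds whenever there is $w$ such that
\begin{equation}\label{eq:independent}
\MI(K:Y)=0\qquad\text{for all bounded convex $K$ and all $Y$ disjoint from $K^{+w}$.}
\end{equation}
Indeed, for general $Y$ this gives $\MI(K:Y)\le2\,|Y\cap K^{+w}|\log d$. Each site of $Y\cap K^{+w}$ is within distance $w+1$ of every point of some unit disc in $K^{+1}$. These discs have bounded overlap, because $\Gamma$ is uniformly discrete. So $|Y\cap K^{+w}|$ is at most a constant times the integral in \eqref{eq:M}.

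\begin{proof}[Proof of Corollary~\ref{cor:ltqo}]
By \eqref{eq:ltqo}, $\omega$ is the only frustration free state. It is therefore pure and periodic. Let $x\in\cA_K$, let $y$ be supported outside $K^{+w}$, and write $P=P_{K^{+w}}$. Then $\omega(xy)=\omega(PxPy)=\omega(x)\omega(y)$. Thus \eqref{eq:independent} holds and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qd}]
Take $\Gamma$ to be the set of edge midpoints, with the origin at a vertex. In Appendix~\ref{app:qd} we verify \eqref{eq:independent} and Haag duality for all cones. So Theorem~\ref{thm:main} applies, and the standing assumption of \cite{BHNV} is satisfied.

Representations of properly infinite factors with separable predual on separable Hilbert spaces are automatically normal \cite[Theorem V.5.1]{Tak}. The objects of $\DHR$ are therefore precisely the extensions of localized sectors, and $\DHR=\SSS$. Under Haag duality, \cite{BHNV} proves the braided equivalences $\Amp\simeq\DHR$ and $\DHR_f\simeq\Rep_f\cD(G)$. By Theorem~\ref{thm:main}(ii), $\DHR\simeq\Hilb(\Rep_f\cD(G))$. As $\cD(G)$ is a finite dimensional ${\rm C}^*$-algebra, this is its category of separable unitary representations.
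\end{proof}

\section{Conclusions}

For a periodic pure state in two dimensions, summable decay of mutual information implies approximate Haag duality and makes the anyon sectors a unitary modular tensor category. No sectors exist other than direct sums of its simple objects. For gapped ground states, the sector category is an invariant of the phase \cite{Oga22}. Parts (i) and (ii) of Theorem~\ref{thm:main} therefore extend to the whole gapped phase of any gapped ground state to which the theorem applies.

The statement one would most like to have assumes a spectral gap in place of (M). We have not proved it. A gap gives exponential decay of correlation functions, and it has recently been shown to give an area law \cite{OAI}, but we do not know how to deduce (M) from these. Our proof uses (M) only in Lemmas~\ref{lem:split} and~\ref{lem:corner}. Since cone algebras of gapped ground states are properly infinite \cite{Oga22}, it would suffice to bound the mutual information between regions that meet only in finitely many corners. No decay to zero is required.

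\appendix

\section{Inclusions of finite index}\label{app:index}

We collect the facts that we use from \cite{Kos,PP,Lon,LR}. All factors have separable predual. For an inclusion of factors $N\subset M$, let $[M:N]$ be the infimum of those $t$ for which there is a normal conditional expectation $\cE:M\to N$ with $t\cE-\id$ completely positive. It is infinite if there is no such $t$. This is the minimal Jones--Kosaki index. It equals $[N':M']$, and it is multiplicative under tensor products and in towers of finite index. If $[M:N]<2$, then $N=M$. If $N'\cap M=\mathbb C$, there is at most one normal conditional expectation, and it is faithful.

A normal unital endomorphism $\alpha$ of a properly infinite factor $N$ has dimension $d(\alpha)=[N:\alpha(N)]^{1/2}$. The dimension is additive, and it is multiplicative under composition and tensor products. If it is finite, then $\alpha$ has a conjugate and a finite dimensional endomorphism algebra. For irreducible $\alpha,\beta$ of finite dimension, $\Hom_N(\alpha\beta,\id)$ is one-dimensional if they are conjugate and zero otherwise.

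Now let $N\subset M$ be an irreducible inclusion of properly infinite factors with finite index $\mu$. Then there is $v\in M$ satisfying \eqref{eq:basis}. We recall why \emph{every} such $v$ has the properties used above.

Let $e$ be the Jones projection. Since $\cE(vv^*)=1$, the operator $v^*ev$ is a projection. The dual expectation maps it to $\mu^{-1}v^*v=1$, so $v^*ev=1$ by faithfulness. It follows that
\[
x=\cE(xv^*)\,v\qquad\text{for all }x\in M .
\]
The coefficient is unique, because $\cE(svv^*)=s$ for $s\in N$. Taking $x=vn$ gives $vn=\theta(n)v$, and uniqueness shows that $\theta$ is multiplicative. This is the dual canonical endomorphism of the inclusion, and $d(\theta)=\mu$. If $v'$ is another solution, then $v'=uv$ and $v=u'v'$ with $u,u'\in N$. Here $u$ is invertible and $uu^*=\cE(v'v'^*)=1$, so $u$ is unitary.

\section{The ground state of the quantum double model}\label{app:qd}

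The computations in this appendix are of a standard kind. We include them to cover exactly the lattice and the cones of \cite{BHNV}.

Each edge $e$ of the triangular lattice carries $\mathbb C[G]$. For a $G$-valued function $g$ on vertices, put $(dg)_e=g_{\partial_0e}\,g_{\partial_1e}^{-1}$. On a large hexagon consider the unit vector $\psi\propto\sum_g|dg\rangle$. It is flat and gauge invariant. As the hexagon grows, these states converge to the unique frustration free ground state $\omega$.

For a finite set $X$ of edges, let $\partial X$ be the set of vertices incident to both $X$ and $X^c$. Summing over the values of $g$ away from $\partial X$, we obtain
\begin{equation}\label{eq:schmidt}
\psi\propto\sum_{h\in G^{\partial X}}a_h\otimes b_h,\qquad a_h\in\cH_X,\quad b_h\in\cH_{X^c}.
\end{equation}
Both $a_h$ and $b_h$ are unchanged when $h$ is multiplied on the right by a constant $k\in G$. Their norms do not depend on $h$.

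\subsection{Independence at a distance}

Take the edges to have length one. A bounded convex set $K$ is strictly enclosed by a simple closed lattice path $\ell$ lying in $K^{+2}$. Let $X$ be the set of edges strictly inside $\ell$, so that $\partial X$ lies on $\ell$. Let $y$ be a local observable whose edges have no vertex on or inside $\ell$.

The operator $y$ does not act on the edges of $\ell$, and the values on these edges determine $h$ up to a constant. Hence $\langle b_h,yb_{h'}\rangle=0$ unless $h'=hk$ for some $k\in G$. Gauge transformations at the vertices of $\partial X$, restricted to $X^c$, permute the $b_h$ transitively and commute with $y$. So $\langle b_h,yb_h\rangle$ does not depend on $h$. Inserting this into \eqref{eq:schmidt} gives $\omega(xy)=\omega(x)\omega(y)$ for all $x\in\cA_X$. This proves \eqref{eq:independent}.

\subsection{Haag duality}

Suppose that $X$ and $X^c$ are both connected as graphs. Then the vectors $a_h$ belonging to different classes $hG$ are orthogonal, and so are the $b_h$. Thus \eqref{eq:schmidt} is a Schmidt decomposition with equal weights, and
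\begin{equation}\label{eq:entropy}
S(X)=(|\partial X|-1)\log|G| .
\end{equation}

Let $\Lambda$ be any open or closed cone. Let $C$ consist of the edges with both endpoints at graph distance at most $n$ from the origin. The edges joining distance $n$ to distance $n+1$ are cyclically ordered. Consecutive ones share a vertex, and their midpoints lie on a convex hexagon. For large $n$, the cone divides them into two non-empty sets of consecutive edges, $A'\subset\Lambda$ and $B'\subset\Lambda^c$. Each of $A'$, $B'$, $CA'$ and $CB'$ is connected and has connected complement. By \eqref{eq:entropy},
\[
S(C|A')+S(C|B')=\big(|\partial(CA')|-|\partial A'|+|\partial(CB')|-|\partial B'|\big)\log|G| .
\]

Only vertices at distance $n$ or $n+1$ contribute. A vertex at distance $n$ lies in $\partial(CA')$ exactly when it lies in $\partial B'$, and in $\partial(CB')$ exactly when it lies in $\partial A'$. A vertex at distance $n+1$ lies in $\partial(CA')$ exactly when it lies in $\partial A'$, and likewise for $B'$. The right side therefore vanishes. Letting $n\to\infty$ gives $\delta(\Lambda)=0$. By Theorem~\ref{thm:index}, or by the criterion of \cite{LvL}, we conclude that $\cR(\Lambda^c)'=\cR(\Lambda)$.

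\end{document}
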